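\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Corr}{\op{Corr}}
\newcommand{\Gr}{\op{Gr}}
\newcommand{\Sym}{\op{Sym}}

\begin{document}

\title[Stable birational types of complete intersections]{On the stable birational types of Fano complete intersections and toric hypersurfaces}
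\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Voisin has shown that the stable birational type of a very general cubic or quartic threefold remembers its Hodge structure. Her argument needs the non-existence of a \emph{cohomological} decomposition of the diagonal. In higher dimension, the usual degeneration methods only exclude a decomposition in the Chow group.

We give a criterion which carries the cohomological obstruction from a stratum of a degeneration, of any codimension, to the very general fiber. It applies to every toric hypersurface whose Newton polytope contains that of a cubic threefold off its boundary. It also applies to Fano complete intersections of any codimension whose largest degree $d$ is at least $3$ and whose index is at most $2d/3$. For a very general such complete intersection $X$, the primitive Hodge structure of $X$ occurs in the cohomology of every smooth projective variety stably birational to $X$. As one consequence, a smooth quartic fourfold which is stably birational to a very general one is isomorphic to it.
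\end{abstract}

\section{Introduction}

Two varieties are stably birational if they become birational after each is multiplied by a projective space. For varieties which are not uniruled, this is just birational equivalence. For Fano manifolds it is far coarser, and most work on it has gone into showing that a given manifold is not stably rational. Once this is known, how much of the manifold does its stable birational type remember?

The main tool in the subject is the decomposition of the diagonal. Voisin \cite{V1} proved that a very general quartic double solid has none, by specializing to the example of Artin and Mumford. Her method was extended by Colliot-Th\'el\`ene and Pirutka \cite{CTP}, and was applied to hypersurfaces of large dimension by Totaro \cite{Tot} and Schreieder \cite{Sch}. Nicaise and Ottem \cite{NO}, building on \cite{NS}, showed that stable irrationality can be inherited from a lower-dimensional stratum of a toric degeneration. Cycle-theoretic counterparts of that principle are due to Pavic and Schreieder \cite{PS} and to Lange and Schreieder \cite{LS}. The very general cubic threefold was settled by Engel, de Gaay Fortman and Schreieder \cite{EGS}.

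The variation of the stable birational type in a family was first studied by Shinder \cite{Shi}. Recently Voisin \cite{V3} obtained a much sharper result in dimension three: a smooth cubic or quartic threefold which is stably birational to a very general one of the same degree is isomorphic to it. Her key observation is that a stable birational equivalence acts non-trivially on the middle cohomology, provided that the diagonal has no decomposition in integral \emph{cohomology}.

This is a stronger requirement than the absence of a decomposition in the Chow group. The Chow-theoretic statement is now known for very general hypersurfaces of all degrees at least four, by work of Hotchkiss and of B\"ohning, von Bothmer, Pirutka and Zhang. An example of Ottem, however, shows that the two notions differ. We refer to \cite[\S 2]{V3} for these results. As Voisin explains there, it is unclear how to carry the cohomological statement through degenerations which are worse than nodal. She leaves it open in dimension at least four, naming quartic and quintic fourfolds and double covers of $\PP^4$ as the first cases, and her results in higher dimension are therefore conditional.

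We prove the cohomological statement for a large class of complete intersections. Recall that a smooth complete intersection of multidegree $(d_1,\dots,d_r)$ in $\PP^{n+r}$ has index $n+r+1-\sum d_j$. We write $H^n_o$ for its primitive rational cohomology.

\begin{theorem}\label{thm: main}
Let $X$ be a very general complex Fano complete intersection of dimension $n\ge 3$ and index $i$. Suppose that its largest degree $d$ satisfies
\[
d\ge 3 \quad\text{and}\quad 3i\le 2d .
\]
\begin{enumerate}
\item $X$ has no cohomological decomposition of the diagonal.
\item If a smooth projective variety $V$ is stably birational to $X$, then $\dim V\ge n$ and $H^n_o(X)$ is isomorphic to a Hodge substructure of $H^n(V,\QQ)$.
\item Up to isomorphism, at most countably many smooth complete intersections of the same dimension and multidegree are stably birational to $X$. If $X$ is a hypersurface, then $X$ is the only one.
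\end{enumerate}
\end{theorem}

The theorem covers all Fano complete intersections of index one or two and dimension at least three, other than intersections of quadrics. Among fourfolds, these are the ones of multidegree $(4)$, $(5)$, $(3,2)$, $(4,2)$, $(3,3)$ and $(3,2,2)$. For cubic and quartic threefolds the theorem is essentially contained in \cite{EGS,V3}, and the cubic threefold is the input to our proof.

Part (1) has a version for Newton polytopes. Let
\[
\Pi=\{u\in\RR_{\ge0}^5 : u_0+\dots+u_4=3,\ u_3+u_4\le 2\}
\]
be the Newton polytope of a cubic threefold containing a coordinate line. Let $\Delta\subseteq\RR^{n+1}$ be a lattice polytope of dimension $n+1$. We say that $\Pi$ \emph{lies inside} $\Delta$ if there is an affine embedding, identifying the affine lattice of $\Pi$ with a saturated affine sublattice of $\ZZ^{n+1}$, which sends $\Pi$ into $\Delta$ but not into the boundary of $\Delta$.

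\begin{theorem}\label{thm: toric intro}
If $\Pi$ lies inside $\Delta$, then a smooth projective model of the very general hypersurface with Newton polytope $\Delta$ has no cohomological decomposition of the diagonal.
\end{theorem}

The proofs rest on a parity count. Suppose that a cycle on $X\times X$ which does not dominate the first factor acts on $H^n_o(X)$ as an integer $m$. We degenerate $X$ and let the cycle act on the complex formed by the cohomology of the strata of the special fiber. We show that this action is given by \emph{integral} cycles which again do not dominate the first factor. On the Hodge structure of a very general cubic threefold, such cycles act by even integers. If that Hodge structure occurs in an odd number of strata, the Hopf trace formula forces $m$ to be even.

Functoriality of weight complexes is a familiar theme; see Gillet and Soul\'e \cite{GS} for integral weight complexes, and T.~Saito \cite{Sai} for the action of correspondences on the weight spectral sequence of a degeneration. What we need is to keep track of integrality and of supports at the same time. The degenerations we use are of the kind introduced by Nicaise and Ottem \cite{NO}.

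This paper is organized as follows. In \S\ref{sec: background} we collect the facts we need about correspondences and cubic threefolds. In \S\ref{sec: criterion} we prove the parity criterion. We apply it to toric hypersurfaces in \S\ref{sec: toric}, and to complete intersections in \S\ref{sec: ci}. Finally, in \S\ref{sec: torelli} we combine these results with Torelli theorems to finish the proof of Theorem~\ref{thm: main}.

\section{Background}\label{sec: background}

We work over $\CC$. Chow groups have integer coefficients, and cohomology has rational coefficients unless we say otherwise. Between Hodge structures, $\Hom$ means morphisms of Hodge structures. A Hodge structure is \emph{of Tate type} if it is a sum of copies of $\QQ(k)$, possibly zero.

Given two polarizable variations of Hodge structure coming from geometry, over an irreducible base, the locus where their fibers admit a non-zero morphism is a countable union of closed subvarieties \cite{CDK}. So if there is no such morphism at one point, there is none at the very general point.

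\subsection{Correspondences and the diagonal}

For connected smooth projective varieties $V$ and $V'$, let
\[
\Corr(V,V')=CH_{\dim V}(V\times V').
\]
An element $\Gamma$ acts by
\[
\Gamma^*:H^q(V')\to H^q(V),\qquad a\mapsto p_{1*}([\Gamma]\cup p_2^*a).
\]

\begin{definition}
We call $\Gamma$ \textbf{negligible} if it is represented by a cycle none of whose components dominates $V$. A \textbf{cohomological decomposition of the diagonal} of $V$ is an equality
\[
[\Delta_V]=[V\times v]+[W]\quad\text{in } H^{*}(V\times V,\ZZ),
\]
where $v$ is a point and $W$ is negligible.
\end{definition}

Negligible correspondences form a two-sided ideal for composition. Modulo this ideal, birational maps and the projections $V\times\PP^k\to V$ become isomorphisms; see \cite{KS} and Voisin's appendix to \cite{Shi}. In particular, having a cohomological decomposition of the diagonal is a stable birational invariant.

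\begin{definition}
Let $Z$ be a smooth projective variety of dimension $q$, and let $H\subseteq H^q(Z)$ be a simple Hodge substructure which is not of Tate type. For any smooth projective $V$, set
\[
M(V)=\Hom(H,H^q(V)).
\]
We call $(Z,H)$ an \textbf{even pair} if $\dim M(Z)=1$ and every negligible element of $\Corr(Z,Z)$ acts on $M(Z)$ by an even integer.
\end{definition}

Whenever $\dim M(V)=1$, an element of $\Corr(V,V)$ acts on $M(V)$ by a rational number. This number is an eigenvalue of an endomorphism of a lattice, so it is an integer.

The first part of the next lemma is the observation of Voisin \cite{V3} recalled in the introduction.

\begin{lemma}\label{lem: stable}
Let $(Z,H)$ be an even pair, and let $V$ be a smooth projective variety stably birational to $Z$. Then:
\begin{enumerate}
\item $M(V)\ne0$;
\item $\dim V\ge\dim Z$;
\item if $\dim M(V)=1$, every negligible element of $\Corr(V,V)$ acts on $M(V)$ by an even integer.
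\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\alpha\in\Corr(Z,V)$ and $\beta\in\Corr(V,Z)$ whose composite $\Theta\in\Corr(Z,Z)$ differs from $\Delta_Z$ by a negligible correspondence. Then $\Theta^*=\alpha^*\beta^*$ acts on $M(Z)$ by an odd integer $u$. This proves (1).

If a negligible $\Gamma$ acts on the line $M(V)$ by $\lambda$, then $\alpha^*\Gamma^*\beta^*$ acts on $M(Z)$ by $u\lambda$. This must be even, which proves (3).

If $\dim V<\dim Z$, the support of $\beta$ does not dominate $Z$. Hence the transpose of $\Theta$ is negligible. The intersection form is non-degenerate on $H$, because $H$ is a whole isotypic component of $H^q(Z)$. So the transpose also acts on $H$ by $u$, a contradiction. This proves (2).
\end{proof}

\subsection{Cubic threefolds}

For a very general cubic threefold $Z$, the Hodge structure $H^3(Z)$ is simple and has only scalar endomorphisms. We use the following theorem; see also \cite[\S2]{V3}.

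\begin{theorem}[Engel, de Gaay Fortman, Schreieder \cite{EGS}]\label{thm: EGS}
A very general cubic threefold has no cohomological decomposition of the diagonal.
\end{theorem}

\begin{corollary}\label{cor: cubic even}
For a very general cubic threefold $Z$, the pair $(Z,H^3(Z))$ is even.
\end{corollary}

\begin{proof}
The integers by which negligible correspondences act on $H^3(Z)$ form a subgroup of $\ZZ$. Since $Z$ has a unirational parametrization of degree two \cite{CG}, the correspondence $2\Delta_Z-2(Z\times z)$ is negligible. So the subgroup contains $2$.

Suppose that it contains $1$, and let $W$ be negligible with $W^*=1$ on $H^3(Z)$. The integral cohomology of $Z$ is torsion-free. Hence $[\Delta_Z]-[W]$ is an integral combination of the classes of
\[
Z\times z,\qquad h\times l,\qquad l\times h,\qquad z\times Z,
\]
where $h$ is a hyperplane section and $l$ is a line. Taking degrees over the first factor shows that the first coefficient is $1$. The other three cycles are negligible. This contradicts Theorem~\ref{thm: EGS}.
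\end{proof}

Let $I$ be the space of cubic forms in the ideal $(y_0,y_1,y_2)$ of $\CC[y_0,\dots,y_4]$. Its monomials correspond to the lattice points of $\Pi$. Every cubic threefold contains a line, so a very general element of $I$ defines a very general cubic threefold.

\begin{lemma}\label{lem: moves}
Let $G\in I$ be very general, let $\mu\in I$ be a monomial, and put $Z_\lambda=\{G+\lambda\mu=0\}$. For any fixed polarizable Hodge structure $K$, we have $\Hom(H^3(Z_\lambda),K)=0$ for all but countably many $\lambda$.
\end{lemma}

\begin{proof}
Let $I'\subseteq I$ consist of the forms which lie in the Jacobian ideal of every smooth member of $I$. It is stable under the stabilizer of $\langle y_0,y_1,y_2\rangle$ in $GL_5$, and this stabilizer contains a Borel subgroup. So if $I'\neq0$, then $I'$ contains the highest weight vector $y_0^3$.

Now take the Fermat form $\sum z_k^3$, and put
\[
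y_0=z_0+\dots+z_4,\qquad y_1=z_0+z_1,\qquad y_2=z_2+z_3 .
\]
The Fermat form lies in $I$, and $y_0^3\notin(z_0^2,\dots,z_4^2)$. Hence $I'=0$.

It follows that $\mu$ is not in the Jacobian ideal of a general $G\in I$. The pencil $Z_\lambda$ therefore moves in moduli, and its period map is non-constant by the Torelli theorem \cite{CG}. Outside a countable set of values of $\lambda$, the Hodge structure $H^3(Z_\lambda)$ is simple and differs from the finitely many simple factors of $K$.
\end{proof}

\subsection{Negligible correspondences in families}

Let $P$ be a smooth projective toric variety. Its cohomology is of Tate type.

\begin{definition}
Let $m\in\ZZ$. A connected smooth subvariety $X\subseteq P$ has \textbf{property $(N_m)$} if there is a negligible $W\in\Corr(X,X)$ such that
\begin{equation}\label{eq: Nm}
(W^*-m)\,H^*(X)\ \subseteq\ \op{Im}\big(H^*(P)\to H^*(X)\big).
\end{equation}
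\end{definition}

A cohomological decomposition of the diagonal gives $W^*=1$ in all positive degrees, so it implies $(N_1)$.

\begin{lemma}\label{lem: spread}
Consider a smooth family of connected subvarieties of $P$ over a smooth irreducible base $S$, whose very general member has property $(N_m)$. Let $T\to S$ be a morphism from a smooth connected curve. Then there are a smooth connected curve $B^\circ$ dominating $T$, with induced family $U\to B^\circ$, and a cycle $\cW$ on $U\times_{B^\circ}U$, such that:
\begin{enumerate}
\item each component of $\cW$ dominates $B^\circ$ but not the first factor $U$;
\item each fiber $\cW_b$ satisfies \eqref{eq: Nm}.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W=W'-W''$ with $W'$ and $W''$ effective. Pairs of effective cycles on the squares of the fibers are parametrized by countably many irreducible varieties projective over $S$. An effective cycle has no component dominating the first factor if and only if it has degree zero over that factor. This condition and \eqref{eq: Nm} depend only on cohomology classes, and they are preserved by parallel transport. So on each parameter variety they hold everywhere or nowhere.

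By assumption, one of the parameter varieties on which they hold dominates $S$, and hence surjects onto $S$. Pull it back to $T$, and normalize a curve in it which dominates $T$.
\end{proof}

\section{Degenerations, weight complexes, and a parity criterion}\label{sec: criterion}

\subsection{Weight complexes of pairs}

A \emph{pair} $(V,E)$ consists of a connected smooth projective variety and a simple normal crossing divisor with ordered components. We write $j:V^\circ=V\setminus E\to V$ for the inclusion. A \emph{stratum of depth $p$} is a connected component of an intersection of $p$ distinct components of $E$. Let $E^{(p)}$ be the disjoint union of these strata, with $E^{(0)}=V$.

The alternating sums of restriction maps give a resolution
\begin{equation}\label{eq: resolution}
j_!\ZZ\ \simeq\ \big[\ZZ_V\to\ZZ_{E^{(1)}}\to\ZZ_{E^{(2)}}\to\cdots\big].
\end{equation}
The rows of the associated spectral sequence are the complexes
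\[
C_q^p(V,E)=H^q(E^{(p)}).
\]
By Deligne \cite{Del}, the spectral sequence degenerates at $E_2$, and
\begin{equation}\label{eq: weights}
H^p\big(C_q^\bullet(V,E)\big)=\Gr^W_qH_c^{p+q}(V^\circ).
\end{equation}

A \emph{morphism of pairs} $f:(V',E')\to(V,E)$ is a morphism with $f^{-1}(E)=E'$ as sets. Put $c=\dim V-\dim V'$. Since $V'^\circ\to V^\circ$ is proper, there is a pullback $f^*$ on cohomology with compact supports. There is also a pushforward
\[
f_*:H^k_c(V'^\circ)\to H^{k+2c}_c(V^\circ),
\]
the transpose of the pullback on ordinary cohomology.

\begin{lemma}\label{lem: functorial}
Under \eqref{eq: weights}, the maps $f^*$ and $f_*$ are induced by chain maps
\[
C_q^\bullet(V,E)\to C_q^\bullet(V',E')\quad\text{and}\quad C_q^\bullet(V',E')\to C^\bullet_{q+2c}(V,E)
\]
with the following property. The entry between strata $S\subseteq V$ and $S'\subseteq V'$ of the same depth vanishes unless $f(S')\subseteq S$. In that case it is an integer multiple of $(f|_{S'})^*$, respectively of $(f|_{S'})_*$.
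\end{lemma}

\begin{proof}
For each component of $E'$, choose a component of $E$ containing its image. As for a refinement of coverings in \v{C}ech theory, this choice defines a map from $f^{-1}$ of the resolution \eqref{eq: resolution} to the corresponding resolution on $V'$. It extends the identity of $f^{-1}j_!\ZZ=j'_!\ZZ$, and its entries are zero or restrictions up to sign. This proves the claim for $f^*$.

Next apply $R\mathcal{H}om(-,\ZZ_V)$ to \eqref{eq: resolution}, filtered by its terms. We obtain $Rj_*\ZZ$ with an increasing filtration whose graded pieces are
\[
R\mathcal{H}om(\ZZ_{E^{(p)}}[-p],\ZZ_V)=\ZZ_{E^{(p)}}[-p].
\]
The $p$-th piece is concentrated in degree $p$, so this is the canonical filtration. Thus $R^pj_*\ZZ=\ZZ_{E^{(p)}}$. Moreover, the spectral sequence of \eqref{eq: resolution} is Poincar\'e dual to the Leray spectral sequence of $j$, after renumbering.

The pullback $H^*(V^\circ)\to H^*(V'^\circ)$ comes from a morphism of Leray spectral sequences. On the initial page this morphism is induced by maps of sheaves of abelian groups
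\[
f^{-1}R^pj_*\ZZ\to R^pj'_*\ZZ .
\]
A map $f^{-1}\ZZ_S\to\ZZ_{S'}$ is the same as a section of $\ZZ_{S'}$ supported in $f^{-1}(S)$. As $S'$ is connected, such a section is an integer, and it is zero unless $f(S')\subseteq S$. So the entries on the initial page are integer multiples of $(f|_{S'})^*$. Transposing proves the claim for $f_*$.
\end{proof}

\begin{proposition}\label{prop: negligible}
Let $p_1,p_2:(V',E')\to(V,E)$ be morphisms of pairs with $\dim V'=\dim V$. Suppose that $p_1$ is a composite of morphisms of pairs
\[
(V',E')\xrightarrow{\ g\ }(D,E'')\xrightarrow{\ \iota\ }(V,E),\qquad \dim D<\dim V .
\]
Then the endomorphism $p_{1*}p_2^*$ of $\Gr_q^WH^*_c(V^\circ)$ is induced by a chain endomorphism of $C^\bullet_q(V,E)$ all of whose entries are actions of negligible correspondences. The entry $H^q(S_2)\to H^q(S_1)$ vanishes unless some stratum $S'$ of $V'$ has $p_1(S')\subseteq S_1$ and $p_2(S')\subseteq S_2$.
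\end{proposition}

\begin{proof}
Compose the chain maps which Lemma~\ref{lem: functorial} attaches to $p_2^*$, $g_*$ and $\iota_*$. The entry $H^q(S_2)\to H^q(S_1)$ is an integral combination of the actions of the cycles
\[
(p_1,p_2)_*[S']\in\Corr(S_1,S_2).
\]
Here $S'\subseteq V'$ and $S''\subseteq D$ run over the strata of the same depth as $S_1$ for which $p_2(S')\subseteq S_2$, $g(S')\subseteq S''$ and $\iota(S'')\subseteq S_1$. Since $\dim S''<\dim S_1$, none of these cycles dominates $S_1$.
\end{proof}

\subsection{The parity criterion}

Fix an even pair $(Z,H)$ with $\dim Z=q$.

\begin{theorem}\label{thm: criterion}
Consider a smooth family of connected subvarieties of $P$ over a smooth irreducible base $S$. Let $t\mapsto X_t$ be its pullback along a morphism from a dense open subset of $\Aff^1\setminus\{0\}$ to $S$.

Suppose that for every $e\ge1$ the family $s\mapsto X_{s^e}$ extends across $s=0$ to a projective morphism with smooth total space, whose fiber over $0$ is supported on a simple normal crossing divisor $E_0$ with the following properties.
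\begin{itemize}
\item[(a)] For each component $V$ of $E_0$, we have $\Hom(H,H^{q-2}(V)(-1))=0$.
\item[(b)] For each stratum $V\subseteq E_0$, either $M(V)=0$, or $\dim M(V)=1$ and $V$ is stably birational to $Z$.
\item[(c)] The number of strata $V\subseteq E_0$ with $M(V)\neq0$ is odd.
\end{itemize}
If the very general member of the family over $S$ has property $(N_m)$, then $m$ is even.
\end{theorem}

\begin{proof}
\emph{Step 1: a global model.} Apply Lemma~\ref{lem: spread} to the family $X_t$, obtaining $U\to B^\circ$ and $\cW$. Let $B$ be the smooth completion of $B^\circ$. Choose $o\in B$ over $t=0$, and let $e$ be the ramification index at $o$. Adjoining $s=t^{1/e}$ to $\CC(B)$ gives an extension unramified over $o$. So we may assume that $s$ is a rational function on $B$ and a local parameter at $o$.

Pull back the given model to a neighborhood of $o$. Then compactify, resolve away from the fiber over $o$, and shrink $B^\circ$. We obtain a smooth projective variety $\pi:\cX\to B$ such that $E=\cX\setminus U$ is a simple normal crossing divisor. It is the disjoint union of the reduced fibers over the points of $B\setminus B^\circ$, and the fiber over $o$ is $E_0$. We arrange that at least one smooth fiber of $\pi$ is part of $E$.

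\emph{Step 2: a chain map.} Take a component of $\cW$. Let $D$ be a resolution of the closure of its image in the first factor $\cX$. Let $V'$ be a resolution of its closure in $\cX\times\cX$ which maps to $D$. We may assume that $V'$ is smooth over $B^\circ$, and that the preimages of $B\setminus B^\circ$ in $D$ and $V'$ have simple normal crossings.

Apply Proposition~\ref{prop: negligible}, and sum over the components of $\cW$ with their multiplicities. We obtain a chain endomorphism $\Phi$ of $C^\bullet_q(\cX,E)$ with negligible entries. It induces on $\Gr^W_qH_c^*(U)$ the corresponding sum of the maps $p_{1*}p_2^*$, which we denote by $\cW^*$. Put
\[
A^\bullet=\Hom\big(H,C^\bullet_q(\cX,E)\big).
\]
The subcomplex $A^{\ge1}$ is a direct sum of complexes, one for each point of $B\setminus B^\circ$. All our maps lie over $B$, so $\Phi$ preserves each summand. Let $A_0^\bullet$ be the summand given by the strata of $E_0$.

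\emph{Step 3: $\Phi$ acts as $m$ on $H^p(A^\bullet)$ for $p\ge1$.} The curve $B^\circ$ is affine, so the Leray spectral sequence gives exact sequences
\[
0\to H^2_c(B^\circ,R^{k-2}\pi_*\QQ)\to H^k_c(U)\to H^1_c(B^\circ,R^{k-1}\pi_*\QQ)\to0 .
\]
The first term is the image of the Gysin map of a smooth fiber. It is therefore pure of weight $k$.

The operator $\cW^*$ comes from an endomorphism of $R\pi_*\QQ|_{B^\circ}$ which acts on stalks by $\cW_b^*$. By \eqref{eq: Nm}, $\cW^*-m$ sends $R^{k-1}\pi_*\QQ$ into the constant subsheaf coming from $H^{k-1}(P)$. Hence $(\cW^*-m)H^k_c(U)$ lies in the mixed Hodge substructure
\[
N^k=H^2_c(B^\circ,R^{k-2}\pi_*\QQ)+\op{Im}\big(H^1_c(B^\circ)\otimes H^{k-1}(P)\to H^k_c(U)\big).
\]
If $k>q+1$, then $\Gr^W_qN^k=0$. If $k=q+1$, then $\Gr_q^WN^k$ is a quotient of $W_0H^1_c(B^\circ)\otimes H^q(P)$, which is of Tate type. In both cases $\Hom(H,\Gr^W_qN^k)=0$. The claim now follows from \eqref{eq: weights} and the semisimplicity of polarizable Hodge structures.

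\emph{Step 4: $\Phi$ acts as $m$ on $H^p(A_0^\bullet)$ for all $p$.} For $p\ge2$, the group $H^p(A_0^\bullet)$ is a direct summand of $H^p(A^\bullet)$, and Step 3 applies.

Let $a\in A_0^1$ be a cocycle. By Step 3, $(\Phi-m)a$ is the coboundary of some morphism $b:H\to H^q(\cX)$. This coboundary lies in $A_0^1$. So $b$ restricts to zero on the smooth fiber which we included in $E$. Now, for a nearby smooth fiber $X'$, the sequence
\[
H^q_{E_0}(\cX)\to H^q(E_0)\to H^q(X')
\]
is exact. This is part of the Clemens--Schmid sequence; for a possibly non-reduced fiber it follows from the decomposition theorem, see \cite{KL}. The image of $H^q_{E_0}(\cX)$ in $H^q(\cX)$ is a quotient of $\bigoplus_V H^{q-2}(V)(-1)$, where $V$ runs over the components of $E_0$ \cite[III, 8.2.8]{Del}. By (a), $b$ restricts to zero on $E_0$. Hence $(\Phi-m)a=0$.

\emph{Step 5: the trace.} By Step 4 and the Hopf trace formula,
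\[
\sum_p(-1)^p\op{tr}(\Phi\,|\,A_0^p)=m\sum_p(-1)^p\dim A_0^p .
\]
The left side is a signed sum of diagonal entries of $\Phi$. Each of these is the action of a negligible self-correspondence of a stratum $V$ on $M(V)$. It is an even integer, by (b) and Lemma~\ref{lem: stable}(3). The sum on the right is odd, by (b) and (c). Therefore $m$ is even.
\end{proof}

\section{The diagonal of a toric hypersurface}\label{sec: toric}

Let $\Delta\subseteq\RR^{n+1}$ be a lattice polytope of dimension $n+1$ such that $\Pi$ lies inside $\Delta$. We identify $\Pi$ with its image. Let $P$ be a smooth projective toric variety whose fan refines the normal fan of $\Delta$. The Laurent polynomials $\sum_{u\in\Delta}c_ux^u$ form a base-point-free linear system on $P$, whose general member is smooth and connected.

We fix very general coefficients $c_u$. Let $Z\subseteq\PP^4$ be the cubic threefold with coefficients $(c_u)_{u\in\Pi}$, and put $H=H^3(Z)$. By Corollary~\ref{cor: cubic even}, the pair $(Z,H)$ is even.

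\subsection{The degeneration and its strata}

Let $X_t\subseteq P$ be defined by
\[
F_t=\sum_{u\in\Pi}c_ux^u+t\sum_{u\in\Delta\setminus\Pi}c_ux^u .
\]
Fix $e\ge1$, and regard $F_{s^e}$ as a Laurent polynomial in $(x,s)$. Let $\Delta_e\subseteq\RR^{n+2}$ be the sum of its Newton polytope and the ray $\{0\}\times\RR_{\ge0}$. The polytope $\Pi=\Pi\times\{0\}$ is the face of $\Delta_e$ on which the last coordinate is minimal.

Take the common refinement of the normal fan of $\Delta_e$ and the fan of $P\times\Aff^1$. Its cones in the hyperplane $\Lambda=\RR^{n+1}\times\{0\}$ are those of $P$. Resolve it by star subdivisions which leave the smooth cones unchanged \cite[Theorem 11.1.9]{CLS}. We obtain a smooth toric variety which is projective over $\Aff^1$ and equals $P\times(\Aff^1\setminus\{0\})$ away from $s=0$.

On this variety, $F_{s^e}$ is a general member of a base-point-free linear system. By Bertini's theorem, its zero locus $\cX_e$ is smooth and meets every torus orbit $O_\sigma$ transversally. In particular $X_t$ is smooth for general $t$. Put
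\[
Y_\sigma^\circ=\cX_e\cap O_\sigma,\qquad Y_\sigma=\cX_e\cap\overline{O}_\sigma .
\]
The fiber of $\cX_e$ over $0$ is supported on a simple normal crossing divisor $E_0$. Its strata are the connected components of the $Y_\sigma$, for the non-zero cones $\sigma$ with $\sigma\cap\Lambda=\{0\}$.

For any cone $\sigma\not\subseteq\Lambda$, the linear forms in the relative interior of $\sigma$ attain their minimum along a bounded face $Q(\sigma)$ of $\Delta_e$. For a bounded face $Q$, the terms of $F_{s^e}$ which lie on $Q$ define a non-degenerate hypersurface $Z_Q$ in a torus of dimension $\dim Q$. Then $Y_\sigma^\circ$ is the product of $Z_{Q(\sigma)}$ with a torus. By the K\"unneth formula,
\begin{equation}\label{eq: kunneth}
W_kH^k(Y^\circ_\sigma)=W_kH^k(Z_{Q(\sigma)}).
\end{equation}

\subsection{Where the cubic threefold occurs}

\begin{lemma}\label{lem: faces}
Let $Q$ be a bounded face of $\Delta_e$. Then
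\[
\Hom\big(H,W_1H^1(Z_Q)(-1)\big)=0 .
\]
Moreover, $\Hom(H,W_3H^3(Z_Q))$ has dimension one if $Q=\Pi$, and is zero otherwise.
\end{lemma}

\begin{proof}
Let $k\in\{1,3\}$. If $k>\dim Q-1$, then $H^k(Z_Q)=0$ because $Z_Q$ is affine. If $k<\dim Q-1$, then $H^k(Z_Q)$ equals the cohomology of the ambient torus, by the Lefschetz theorem of \cite[\S3]{DK}; it is then pure of weight $2k$. So $W_kH^k(Z_Q)=0$ unless $\dim Q=k+1$.

Suppose that $\dim Q\le4$ and $Q\ne\Pi$. Then some lattice point $u\in\Pi$ is not on $Q$. Varying $c_u$ alone leaves $Z_Q$ unchanged. By Lemma~\ref{lem: moves}, the groups in question vanish for all but countably many values of $c_u$. Hence they vanish for very general coefficients. There are only countably many pairs $(e,Q)$, so one choice of coefficients works for all of them.

Finally, $Z_\Pi$ is the complement in $Z$ of the five coordinate hyperplane sections. These are smooth cubic surfaces, so their first cohomology vanishes. Therefore $H^3(Z)\to W_3H^3(Z_\Pi)$ is an isomorphism.
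\end{proof}

\begin{lemma}\label{lem: toric strata}
The divisor $E_0$ satisfies conditions {\rm(a)}, {\rm(b)} and {\rm(c)} of Theorem~\ref{thm: criterion}.
\end{lemma}

\begin{proof}
For any cone $\tau\not\subseteq\Lambda$ we have $H^1(Y_\tau)=W_1H^1(Y^\circ_\tau)$. By \eqref{eq: kunneth} and Lemma~\ref{lem: faces},
\[
\Hom(H,H^1(Y_\tau)(-1))=0 .
\]
This gives (a).

For $\sigma\not\subseteq\Lambda$ there is an exact sequence
\[
\bigoplus_\tau H^1(Y_\tau)(-1)\to H^3(Y_\sigma)\to W_3H^3(Y_\sigma^\circ)\to0,
\]
where $\tau$ runs over the cones having $\sigma$ as a facet. So $M(Y_\sigma)$ has dimension one if $Q(\sigma)=\Pi$, and is zero otherwise. In the first case $Y_\sigma$ is connected and birational to the product of $Z$ with a torus. This gives (b).

Let $N$ be the normal cone of the face $\Pi$. A linear form in $N\cap\Lambda$ attains its minimum over $\Delta$ on all of $\Pi$. Since $\Pi$ is not in the boundary of $\Delta$, this form is zero. Thus every cone with $Q(\sigma)=\Pi$ gives a stratum of $E_0$. The relative interiors of these cones partition the relative interior of $N$. Taking Euler characteristics with compact supports, we get
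\[
\sum_{Q(\sigma)=\Pi}(-1)^{\dim\sigma}=(-1)^{\dim N}.
\]
So the number of these cones is odd, which is (c).
\end{proof}

Theorem~\ref{thm: criterion} now yields the main result of this section. Its case $m=1$ is Theorem~\ref{thm: toric intro}.

\begin{theorem}\label{thm: toric}
Suppose that $\Pi$ lies inside $\Delta$. If the very general hypersurface $X\subseteq P$ with Newton polytope $\Delta$ has property $(N_m)$, then $m$ is even. \qed
\end{theorem}

\subsection{Polytopes containing $\Pi$}

\begin{lemma}\label{lem: functions}
Let $N\ge2$ and $5d\ge3N$. There are $N$ integral affine functions on $\Pi$, non-negative and not identically zero, whose sum is $d$. If $N\ge5$, then $\Pi$ lies inside the simplex
\[
\{a\in\RR^N_{\ge0}: a_1+\dots+a_N=d\}.
\]
\end{lemma}

\begin{proof}
Write $N=5k+\rho$ with $0\le \rho\le4$. Take $k$ copies of the list $u_0,\dots,u_4$, followed by the $\rho$ functions below.
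\[
\begin{array}{c|l|c}
\rho&\text{functions}&\text{sum}\\ \hline
1&1&1\\
2&1,\ 1&2\\
3&u_3,\ u_4,\ 2-u_3-u_4&2\\
4&u_3,\ u_4,\ 2-u_3-u_4,\ 1&3
\end{array}
\]
The total sum is $\lceil 3N/5\rceil$. Add the constant $d-\lceil 3N/5\rceil$ to the first function.

These functions map $\Pi$ into the simplex and into none of its facets. If $k\ge1$, the first five functions recover $u_0,\dots,u_4$. So the map is an embedding onto a saturated affine sublattice.
\end{proof}

\begin{example}
Let $X$ be a very general divisor of multidegree $(d_1,\dots,d_k)$ in $\PP^{n_1}\times\dots\times\PP^{n_k}$. Suppose that $n_1\ge4$, and that $5d_j\ge3(n_j+1)$ for all $j$. Applying Lemma~\ref{lem: functions} to each factor shows that $\Pi$ lies inside the Newton polytope. So $X$ has no cohomological decomposition of the diagonal.
\end{example}

\begin{example}\label{ex: double}
The general double cover of $\PP^n$ branched in degree $2k$ is, after completing the square, birational to the general hypersurface with Newton polytope
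\[
\{(a,w)\in\RR^{n+1}_{\ge0}\times\RR_{\ge0}: a_0+\dots+a_n+kw=2k\}.
\]
The slice $w=1$ is the simplex of Lemma~\ref{lem: functions} with $N=n+1$ and $d=k$. So if $n\ge4$ and $5k\ge3(n+1)$, the very general such double cover has no cohomological decomposition of the diagonal. This includes the sextic and octic double fourfolds.
\end{example}

\section{The diagonal of a Fano complete intersection}\label{sec: ci}

Let $X\subseteq\PP^{n+r}$ be a very general complete intersection as in Theorem~\ref{thm: main}, with degrees
\[
d=d_1\ge\dots\ge d_r\ge2 .
\]
The monodromy group of $H^n_o(X)$ is Zariski dense in the symplectic or orthogonal group \cite{Bea}. A subgroup of finite index lies in the Mumford--Tate group. Hence $H^n_o(X)$ is simple, is not of Tate type, and has only scalar endomorphisms. The rest of $H^*(X)$ comes from $\PP^{n+r}$. Therefore a negligible correspondence acts on $H^n_o(X)$ by an integer $m$, and then $X$ has property $(N_m)$.

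\subsection{Splitting off a hyperplane}\label{sec: split}

Suppose that $r\ge2$. Let $Y$ be the intersection of very general hypersurfaces of degrees $d_1,\dots,d_{r-1}$. Let $F$, $G$ and $L$ be very general forms of degrees $d_r$, $d_r-1$ and $1$. Consider the family
\[
X_t=Y\cap\{GL=tF\},
\]
and put
\[
Z=Y\cap\{G=L=0\},\qquad R=Z\cap\{F=0\}.
\]
These are smooth complete intersections of dimensions $n-1$ and $n-2$.

Near $t=0$, the total space is singular only along $R$, where it has transversal threefold nodes. Blowing up the Weil divisor $\{L=t=0\}$ gives a projective semistable model. Its special fiber has two components, which meet along $Z$:
\[Y_0=\op{Bl}_R(Y\cap\{L=0\}),\qquad Y_1=Y\cap\{G=0\}.
\]
The base change $t=s^e$ produces transversal $A_{e-1}$ singularities along $Z$. Their standard resolution is projective, and its special fiber is a chain
\[
E_0=Y_0\cup P_1\cup\dots\cup P_{e-1}\cup Y_1 .
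\]
Here each $P_k$ is a Zariski locally trivial $\PP^1$-bundle over $Z$. The $e$ strata of depth two are isomorphic to $Z$.

\subsection{Even pairs from complete intersections}

\begin{theorem}\label{thm: ci even}
For $X$ as in Theorem~\ref{thm: main}, the pair $(X,H^n_o(X))$ is even.
\end{theorem}

\begin{proof}
We must show that $(N_m)$ forces $m$ to be even. We use induction on $n$.

\emph{Case $r=1$.} Here $i=n+2-d$, so the condition $3i\le2d$ reads $5d\ge3(n+2)$. Apply Lemma~\ref{lem: functions} with $N=n+2$, and then Theorem~\ref{thm: toric} with $P=\PP^{n+1}$.

\emph{Case $r\ge2$ and $n\ge4$.} Use the degeneration of \S\ref{sec: split}. The variety $Z$ is a very general complete intersection of dimension $n-1$, with the same index and the same largest degree as $X$. By induction, $(Z,H)$ is even for $H=H^{n-1}_o(Z)$. We take $q=n-1$.

The cohomology of a smooth complete intersection is of Tate type outside the middle degree. By the blow-up and projective bundle formulas, the following groups are therefore of Tate type:
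\[
H^{n-1}(Y_0),\qquad H^{n-1}(Y_1),\qquad H^{n-3}(V)\ \text{ for each component $V$ of $E_0$}.
\]
Also $\dim M(P_k)=\dim M(Z)=1$. So (a) and (b) hold. The number of strata with $M\neq0$ is $(e-1)+e$, which is odd. Theorem~\ref{thm: criterion} applies.

\emph{Case $r\ge2$ and $n=3$.} The only possible multidegree is $(3,2)$. We use the same degeneration. Now $Y_1$ is a very general cubic threefold, and we take $(Y_1,H)$ with $H=H^3(Y_1)$ as our even pair.

The surface $Z$ is a cubic surface, so $Z$ and the $P_k$ have no odd cohomology. No component of $E_0$ has any $H^1$. It remains to show that $M(Y_0)=0$, for then $Y_1$ is the only stratum with $M\neq0$. We have
\[
H^3(Y_0)=H^3(Y\cap\{L=0\})\oplus H^1(R)(-1).
\]
The curve $R$ has genus $4$, so the second summand is too small to contain the simple ten-dimensional Hodge structure $H$.

For the first summand, add $\lambda G^3$ to the equation of $Y$. This leaves $Y_1$ unchanged. Since $Z$ contains a line, the cubic threefold $Y\cap\{L=0\}$ moves in a pencil as in Lemma~\ref{lem: moves}, with $y_0=G$ and $\mu=y_0^3$. So for very general $Y$ its Hodge structure is not isomorphic to $H$. Theorem~\ref{thm: criterion} applies once more.
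\end{proof}

\section{Torelli theorems and stable birational types}\label{sec: torelli}

\subsection{Generic Torelli with rational coefficients}

Let $X$ be a very general hypersurface of degree $d\ge3$ and dimension $n\ge3$. Let $X'$ be a smooth hypersurface of the same degree and dimension. If the rational Hodge structures $H^n_o(X)$ and $H^n_o(X')$ are isomorphic, then so are the infinitesimal variations of Hodge structure of $X$ and $X'$. For this reason the variational Torelli theorems hold with rational coefficients; see \cite[\S1]{V2} and \cite[\S4]{V3}.

\begin{theorem}[Donagi \cite{Don}, Cox and Green \cite{CoG}]\label{thm: Donagi}
With $X$ and $X'$ as above, suppose that $d$ does not divide $n+2$. If $d=4$, suppose also that $4$ does not divide $n$. If $H^n_o(X)\cong H^n_o(X')$, then $X\cong X'$.
\end{theorem}

In the range $3(n+2)/5\le d\le n+1$, this leaves only the quartic fourfold. Generic Torelli for the remaining quartics is treated in recent work of Lin and Zhang \cite{LZ}. We give a short direct proof of the case we need. The idea of using the syzygies of the Veronese variety comes from \cite{CoG}.

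\subsection{The quartic fourfold}

Let $S=\bigoplus S_k$ be the polynomial ring in six variables. Let $\mathcal I\subseteq\Sym(S_2)$ be the ideal of the quadratic Veronese variety. We use three facts from \cite{JPW}:
\begin{itemize}
\item $\mathcal I$ is generated by $\mathcal I_2=\ker(\Sym^2S_2\to S_4)$;
\item the relations among these generators are generated by the space $T_1\subseteq \mathcal I_2\otimes S_2$ of linear relations, which is an irreducible $GL_6$-module;
\item the space $T_2\subseteq T_1\otimes S_2$ of linear second syzygies is non-zero.
\end{itemize}

\begin{lemma}\label{lem: veronese}
Let $F'\in S_4$ define a smooth hypersurface. Let $\alpha$ be a linear automorphism of $S_2$, and write $f\mapsto\bar f$ for the ring homomorphism $\Sym(S_2)\to S$ which extends $\alpha$. Suppose that $\bar f$ lies in the Jacobian ideal of $F'$ for every $f\in\mathcal I_2$. Then $\alpha=\Sym^2g$ for some $g\in GL(S_1)$.
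\end{lemma}

\begin{proof}
If $\bar f=0$ for all $f\in\mathcal I_2$, then $\alpha$ preserves the Veronese variety, and we are done. Assume otherwise. Choose linear maps $\ell_a:\mathcal I_2\to S_1$ with
\[
\bar f=\sum_a\ell_a(f)\,\partial_aF'.
\]
The partial derivatives of $F'$ form a regular sequence of cubics. So they have no relations with quadratic coefficients, and their relations with cubic coefficients are Koszul relations. Thus for $\tau=\sum f_j\otimes x_j\in T_1$ there is a unique constant matrix $\kappa(\tau)$ with
\[
\sum_j\ell_a(f_j)\,\alpha(x_j)=\sum_b\kappa_{ab}(\tau)\,\partial_bF'\qquad\text{for all }a.
\]

For $\sum\tau_j\otimes y_j\in T_2$ we obtain
\[
\sum_b\Big(\sum_j\kappa_{ab}(\tau_j)\,\alpha(y_j)\Big)\partial_bF'=0 .
\]
The coefficients are quadratic, so they vanish. Hence $\kappa$ vanishes on the smallest subspace $T'\subseteq T_1$ with $T_2\subseteq T'\otimes S_2$. That subspace is a non-zero $GL_6$-submodule, so $\kappa=0$.

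It follows that each $\ell_a$ extends to a homomorphism $\mathcal I\to S$ of $\Sym(S_2)$-modules. In particular,
\[
\bar f\,\ell_a(f')=\bar f'\,\ell_a(f)\qquad\text{for all } f,f'\in\mathcal I_2 .
\]
Choose $f$ and $a$ with $\bar f\ne0$ and $\ell_a(f)\ne0$. Then every $\bar f'$ is divisible by $c=\bar f/\gcd(\bar f,\ell_a(f))$, a form of degree at least three.

Let $D\subseteq\PP^5$ be the scheme $\{c=0\}$. The embedding of $\PP^5$ defined by $\alpha$ sends $D$ into the Veronese variety. So there is a morphism $\psi:D\to\PP^5$, with an isomorphism $\psi^*\cO(2)\cong\cO_D(2)$, under which $\psi^*$ is given on $S_2$ by $\alpha$. By the Grothendieck--Lefschetz theorem $\op{Pic}(D)=\ZZ$, so $\psi^*\cO(1)\cong\cO_D(1)$. Since $\deg c\ge3$, we have $H^0(D,\cO(k))=S_k$ for $k\le2$. Thus $\psi^*$ gives a linear map $g:S_1\to S_1$, and after rescaling it, $\alpha=\Sym^2g$.
\end{proof}

\begin{proposition}\label{prop: quartic}
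The conclusion of Theorem~\ref{thm: Donagi} holds for $d=n=4$.
\end{proposition}

\begin{proof}
Let $F$ and $F'$ be the equations of $X$ and $X'$, and let $R$ and $R'$ be their Jacobian rings. Both have socle degree $12$, and $R_2=R'_2=S_2$. The isomorphism of infinitesimal variations of Hodge structure gives linear isomorphisms
\[
\alpha:R_2\to R'_2,\qquad\gamma:R_4\to R'_4,\qquad\delta:R_6\to R'_6,
\]
with $\delta(xv)=\alpha(x)\gamma(v)$.

We use the symmetrizer lemma \cite{Don,DG}. For $b=2$ and $b=4$, it says that a linear map $\varphi:R'_2\to R'_b$ with $x\varphi(y)=y\varphi(x)$ for all $x,y$ is multiplication by an element of $R'_{b-2}$.

The case $b=4$ gives a linear map $\beta:R_2\to R'_2$ with $\gamma(xy)=\alpha(x)\beta(y)$. The case $b=2$ then shows that $\beta\alpha^{-1}$ is a scalar, which is non-zero. After rescaling $\gamma$, we have $\gamma(xy)=\alpha(x)\alpha(y)$.

So $\alpha$ satisfies the hypothesis of Lemma~\ref{lem: veronese}, and $\alpha=\Sym^2g$. It follows that $g$ identifies the degree four parts of the Jacobian ideals of $F$ and $F'$. By Donagi's form of the Mather--Yau theorem \cite{Don}, $F$ and $F'$ are projectively equivalent.
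\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
By Theorem~\ref{thm: ci even}, no negligible correspondence acts as the identity on $H^n_o(X)$. This proves (1). Part (2) follows from Lemma~\ref{lem: stable}.

Let $X'$ be a smooth complete intersection of the same dimension and multidegree which is stably birational to $X$. By (2), and since $H^n_o(X)$ is simple and not of Tate type, we have $H^n_o(X')\cong H^n_o(X)$. The polarization is unique up to a scalar, so the period point of $X'$ lies in a countable subset of the period domain. By the infinitesimal Torelli theorem for complete intersections \cite{Fle}, there are at most countably many possibilities for $X'$ up to isomorphism.

If $X$ is a hypersurface, then $(n+2)/2<d<n+2$, so $d$ does not divide $n+2$. If moreover $d=4$, then $n\le4$. Hence $X'\cong X$, by Theorem~\ref{thm: Donagi} and Proposition~\ref{prop: quartic}.
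\end{proof}

\begin{remark}
The bound on the index reflects a real limitation of the argument. We make the Hodge structure of a cubic threefold appear in the weight three part of a limit of $H^n(X)$. This requires $H^{n-1,1}(X)\neq0$, which for a Fano complete intersection means $i\le d$. Our results say nothing when $3i>2d$, and in particular nothing about cubic fourfolds. Of the five families of fourfolds singled out in \cite[\S2]{V3}, we settle all but the quartic double covers of $\PP^4$.
\end{remark}

In codimension at least two, the only missing ingredient for uniqueness in Theorem~\ref{thm: main}(3) is a generic Torelli theorem with rational coefficients. We therefore close with the following.

\begin{conjecture}
Let $X$ be as in Theorem~\ref{thm: main}. Every smooth complete intersection of the same dimension and multidegree which is stably birational to $X$ is isomorphic to $X$.
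\end{conjecture}

\end{document}
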